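\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newcommand{\A}{\mathcal A}
\newcommand{\N}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathbf M}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[On Fermat Quotients]{On Fermat Quotients to the Bases $2^a3^b$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Hankel determinant of harmonic sums is used to rule out linear relations
between the Fermat quotients $q_p(2)$ and $q_p(3)$. Every nontrivial
congruence $a\,q_p(2)+b\,q_p(3)\equiv c \pmod p$ with fixed integer
coefficients fails for a positive proportion of the primes $p$. In
particular, a positive proportion of the primes are not Mirimanoff primes,
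and each base $2^a3^b\neq1$ has a positive proportion of non-Wieferich
primes. It also follows that $1$, $\log_{\A}2$ and $\log_{\A}3$ are linearly
independent over $\mathbb Q$ in the ring of integers modulo infinitely large
primes. All these results are unconditional.
\end{abstract}
\maketitle

\section{Introduction}

In [B], Bachmann proved that $2^{p-1}\not\equiv1$ mod $p^2$ for infinitely
many primes $p$. He adapted a determinant method which Matsusaka [M] had
introduced for finite multiple zeta values. Ogarko [O] then showed that these
primes have lower density greater than $1/3$, and Nishibuchi [N] treated the
Fibonacci analogue. Assuming the $abc$ conjecture, Silverman [S] had obtained
infinitely many such primes for every integer base $g\geq2$. But as far as we
know, the problem has remained open for each $g$ which is not a power of $2$.
The first case is Mirimanoff's congruence $3^{p-1}\equiv1$ mod $p^2$ [Mi],
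whose only known solutions are $11$ and $1006003$. We will settle the problem
for all bases composed of the primes $2$ and $3$.

\begin{theorem}
Let $g=\pm2^a3^b$ with $a,b\in\mathbb Z$ not both zero. Then the primes $p$
with $g^{p-1}\not\equiv1$ mod $p^2$ have lower density at least $1/70$ among
all primes.
\end{theorem}

This covers the bases $3,6,12,18,24,\dots$, no two of which are
multiplicatively dependent. It is best viewed as a statement of linear
independence. The {\it Fermat quotient}
$$q_p(g)=\frac{g^{p-1}-1}{p}$$
satisfies $q_p(gg')\equiv q_p(g)+q_p(g')$ mod $p$. So
$\log_{\A}g=(q_p(g)\bmod p)_p$ defines a homomorphism from $\mathbb Q^\times$
to the additive group of the $\mathbb Q$-algebra
$$\A=\Big(\prod_p\mathbb Z/p\mathbb Z\Big)\Big/
\Big(\bigoplus_p\mathbb Z/p\mathbb Z\Big)$$
of [KZ]. Matsusaka and Seki [MS] showed that zero is the only rational value
such a logarithm can take, and Bachmann's theorem says that
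$\log_{\A}2\neq0$. For two logarithms we have

\begin{theorem}
The elements $1$, $\log_{\A}2$ and $\log_{\A}3$ are linearly independent over
$\mathbb Q$.
\end{theorem}

It is a case of the following natural expectation.

\begin{conjecture}
The elements $1$ and $\log_{\A}\ell$, where $\ell$ runs over all primes, are
linearly independent over $\mathbb Q$.
\end{conjecture}

Both theorems come from one inequality, which is uniform in the coefficients
of the relation. See Theorem 6.1.

As in [M] and [B], we construct a nonzero rational determinant and compare
its size with the powers of primes which a relation would force it to
contain. Their determinants acquire these powers from a matrix of low rank
modulo $p$. Ours is an interpolation determinant, and a relation modulo $p$
removes one factor $p$ from its denominator for each pair of nodes at distance
$p$. One set of nodes will serve for all combinations of $q_p(2)$ and
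$q_p(3)$. Two further savings are needed. One is archimedean and comes from
analytic continuation to a slit plane (Section 4). The other is $3$-adic and
is the counterpart of the $2$-adic estimate by divided differences in
[O, Section 4]. Families of indices with unequal lengths, which we also use,
appear in [N] and [O].

The constant $1/70$ has not been optimized, and for powers of $2$ the density
in [O] is much better. We do not know how to treat any given base with a prime
factor larger than $3$.

\section{Fermat quotients and harmonic sums}

The following conventions are in force throughout.

\begin{itemize}
\item $a,b,c$ are integers with $(a,b)\neq(0,0)$, and $H=\max(|a|,|b|,|c|)$.

\item A prime $p\geq5$ is {\it special} if
$a\,q_p(2)+b\,q_p(3)\equiv c$ mod $p$. The set of the other primes $p\geq5$
is $\N$.

\item $v_p$ is the $p$-adic valuation and $x_+=\max(x,0)$. For a finite list
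$S$ of numbers, $\Delta(S)$ is its Vandermonde determinant.

\item All $O$-terms and $o$-terms are independent of $a,b,c$.
\end{itemize}

Define a function of period $6$ on $\mathbb Z$ by
$$e(k)=\begin{cases}
-3a-4b&\text{if $k\equiv0$ mod $6$,}\\
3a-4b&\text{if $k\equiv3$ mod $6$,}\\
0&\text{if $3\nmid k$.}
\end{cases}$$
Note that $e(0)$ and $e(3)$ are not both zero.

\begin{lemma}
For every prime $p\geq5$,
$$\sum_{0<k<p}\frac{e(k)}{k}\equiv2\big(a\,q_p(2)+b\,q_p(3)\big)\pmod p.$$
\end{lemma}

\begin{proof}
The left-hand side equals
$\frac{3a-4b}{3}\sum_{0<k<p/3}\frac1k-a\sum_{0<k<p/6}\frac1k$. Now substitute
the classical congruences (see [L])
$$\sum_{0<k<p/3}\frac1k\equiv-\frac32\,q_p(3),\qquad
\sum_{0<k<p/6}\frac1k\equiv-2\,q_p(2)-\frac32\,q_p(3)\pmod p.$$
\end{proof}

Call an integer {\it admissible} if it is either a positive multiple of $6$,
or negative and prime to $6$. For admissible $y$, put
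\begin{equation}
R(y)=\begin{cases}
\displaystyle\sum_{0<i\leq y}\frac{e(i-y)}{i}&\text{if $y>0$,}\\[4mm]
\displaystyle 2c-\sum_{y<i<0}\frac{e(i-y)}{i}&\text{if $y<0$.}
\end{cases}
\end{equation}
We also put
$$\eta(x)=\frac{e(3)}{x+3}+\frac{e(0)}{x+6}.$$

\begin{lemma}
Let $y$ be admissible and $p$ be a prime.
\begin{enumerate}
\item If $y+6$ is admissible, then $R(y+6)-R(y)=\eta(y)$.
\item If $|y|<p^{h+1}$ with $h\geq0$ an integer, then $v_p(R(y))\geq-h$.
\item Let $p\geq5$ and $y=r+jp$ with $0<r<p$. If $-1\leq j\leq2$, or if
$j=-2$ and $3\mid r$, then $v_p(R(y))\geq0$.
\item If $p$ is special and $0<y<p$, then $y-p$ is admissible and
$R(y)\equiv R(y-p)$ mod $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) and (2) are read off from (2.1). In (1), note that $y$ and $y+6$ have the
same sign.

(3) If $0\leq j\leq2$, the only multiples of $p$ that can occur as $i$ are $p$
and $2p$, and $e(i-y)=e(i)=0$ for both. If $j=-1$, no multiple of $p$ occurs.
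If $j=-2$, only $i=-p$ occurs, and $e(i-y)=e(p-r)=0$ when $3\mid r$.

(4) Replace $i$ by $k=i+p$ in the sum defining $R(y-p)$. Since $6\mid y$, we
get
$$R(y)-R(y-p)\equiv\sum_{0<k\leq y}\frac{e(k)}k+\sum_{y<k<p}\frac{e(k)}k-2c
\pmod p.$$
This vanishes by Lemma 2.1.
\end{proof}

\noindent{\bf Example 2.1.} Take $(a,b,c)=(0,1,0)$, so that the special primes
are the Mirimanoff primes. Then $R(6)=R(-5)=-2$ and $R(-1)=0$. The values at
$6$ and $-5$ agree, and $11$ is special. The values at $6$ and $-1$ differ
modulo $7$, so $7$ is not special.

\section{The determinant $D_n$}

Let $n\geq7$ be an integer. We will work with the sets
$$\begin{aligned}
Y^+&=\{6,12,\dots,18n\},\\
Y^-&=\{y\in\mathbb Z\,;\,-6n<y<0,\ \gcd(y,6)=1\},\\
Z&=\{-6,-12,\dots,-6n\},
\end{aligned}$$
which have $3n$, $2n$ and $n$ elements. Let $Y=Y^+\cup Y^-$ and $X=Y\cup Z$,
and put
$$Q(x)=\prod_{y\in Y}(x-y),\qquad W(x)=\prod_{w\in Z}(x-w).$$
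For a polynomial $f$, define
\begin{equation}
\LL(f)=\sum_{y\in Y}f(y)\,R(y)\,\frac{W(y)}{Q'(y)}.
\end{equation}
The factor $W$ serves to cancel some of the denominators of $R$. Let $d=2n-2$,
and let $\M$ be the $d\times(d+4)$ Hankel matrix
$$\M=\big(\LL(x^{i+l})\big)_{0\leq i\leq2n-3,\ 0\leq l\leq2n+1}.$$
The four extra columns allow a zero estimate in the manner of Shidlovskii's
lemma, with a difference equation in place of a differential equation.

\begin{theorem}
The matrix $\M$ has rank $d$.
\end{theorem}

\begin{proof}
Otherwise there is a polynomial $P\neq0$ of degree at most $2n-3$ with
$\LL(x^lP)=0$ for $0\leq l\leq2n+1$. Let $T$ be the polynomial of degree less
than $5n$ with $T(y)=P(y)W(y)R(y)$ for all $y\in Y$. Expanding at infinity, we
have
$$\frac{T(z)}{Q(z)}=\sum_{y\in Y}\frac{T(y)}{Q'(y)(z-y)}
=\sum_{l\geq0}\frac{\LL(x^lP)}{z^{l+1}}.$$
So $\deg T\leq3n-3$.

Put $F=T/(PW)$ and $V(x)=(x+6)W(x+6)=(x+6n+6)W(x)$. Consider
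$$\begin{aligned}
N(x)&=(x+3)V(x)P(x)P(x+6)\big(F(x+6)-F(x)-\eta(x)\big)\\
&=(x+3)\big((x+6)P(x)T(x+6)-(x+6n+6)P(x+6)T(x)\big)\\
&\qquad-(x+3)V(x)\eta(x)P(x)P(x+6).
\end{aligned}$$
The second expression shows that $N$ is a polynomial of degree at most $5n-4$.
If $y$ and $y+6$ both lie in $Y$, it also gives
$$N(y)=(y+3)V(y)P(y)P(y+6)\big(R(y+6)-R(y)-\eta(y)\big)=0$$
by Lemma 2.2 (1). The set $Y$ consists of three progressions with difference
$6$, so there are $5n-3$ such $y$. Hence $N=0$, and
$\eta(x)=F(x+6)-F(x)$.

The residues of $F(x+6)-F(x)$ at the points of any coset of $6\mathbb Z$ add
up to zero. Taking the cosets of $0$ and $3$, we get $e(0)=e(3)=0$, a
contradiction.
\end{proof}

Fix a nonzero $d\times d$ minor $D_n$ of $\M$. To normalize it, let $\eps_x=1$
for $x\in Y$ and $\eps_x=-1$ for $x\in Z$, and put
$$\Pi=\prod_{x,x'\in X,\ x<x'}(x'-x)^{\eps_x\eps_{x'}},\qquad
\delta_p=v_p(D_n)+\tfrac12\,v_p(\Pi).$$
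Since $D_n$ is a nonzero rational number,
\begin{equation}
\sum_p\delta_p\log p=\log\big(|D_n|\,\Pi^{1/2}\big).
\end{equation}
We will bound the right-hand side from above in Section 4, and each $\delta_p$
from below in Section 5.

\section{The size of $D_n$}

\begin{theorem}
We have
$$\log\big(|D_n|\,\Pi^{1/2}\big)\leq-\frac92\,n^2+2n\log H+O(n^{3/2}).$$
\end{theorem}

The proof rests on two lemmas. Let $\Gamma$ be the union of the positively
oriented circles $|z+m|=1/4$, $m=1,2,\dots$. The first lemma moves $\LL$ away
from the positive nodes.

\begin{lemma}
There is a continuous function $\omega=O(H)$ on $\Gamma$ such that
$$\LL(f)=\frac1{2\pi\sqrt{-1}}\int_\Gamma f(z)\frac{W(z)}{Q(z)}\,\omega(z)\,dz$$
whenever $\deg f\leq4n-2$. The integral converges absolutely.
\end{lemma}

\begin{proof}
The meromorphic function
$$R_0(z)=\sum_{k\geq1,\ 3\mid k}e(k)\Big(\frac1k-\frac1{z+k}\Big)$$
satisfies $R_0(0)=0$ and $R_0(z+6)-R_0(z)=\eta(z)$. So $R_0=R$ on $Y^+$. By
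Lemma 2.2 (1), every value of $R-R_0$ on $Y^-$ equals its value at $-1$ or at
$-5$, and is therefore $O(H)$.

The function $F=fW/Q$ vanishes to order at least $2$ at infinity. For
$3\mid k$, the residue theorem gives
$$\sum_{y\in Y}\Big(\frac1k-\frac1{y+k}\Big)\operatorname{Res}_yF=F(-k).$$
Multiplying by $e(k)$ and summing over $k$, we obtain
$$\LL(f)=\sum_{y\in Y^-}\big(R(y)-R_0(y)\big)\operatorname{Res}_yF
+\sum_{k\geq1,\ 3\mid k}e(k)F(-k).$$
So on the circle around $-m$ we take $\omega=R(-m)-R_0(-m)$ if $-m\in Y^-$,
and $\omega(z)=e(m)/(z+m)$ otherwise.
\end{proof}

Let $\tilde Y$ be $Y$ without its four largest elements, and
$\tilde Q(z)=\prod_{y\in\tilde Y}(z-y)$.

\begin{lemma}
For $z_1,\dots,z_d\in\Gamma$,
$$|\Delta(z_1,\dots,z_d)|^2\prod_{i=1}^d\Big|\frac{W(z_i)}{\tilde Q(z_i)}\Big|
\leq\Pi^{-1/2}\exp\Big(-\frac92\,n^2+O(n^{3/2})\Big)\prod_{i=1}^d|z_i|^{-3/2}.$$
\end{lemma}

\begin{proof}
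For each $x\in\tilde X=\tilde Y\cup Z$, we choose a square root $\beta_x$ of
$-x$. For $x>0$, take $\beta_x=\sqrt{-1}\sqrt x$. For $x<0$, take
$\beta_x=\sigma_x\sqrt{|x|}$, where the signs $\sigma_x$ are such that
$\eps_x\sigma_x$ alternates along the negative elements of $\tilde X$. Put
$$\Pi_\pm=\prod_{x,x'\in\tilde X,\ x<x'}|\beta_x\pm\beta_{x'}|^{\eps_x\eps_{x'}},
\qquad
G=\prod_{y,y'\in\tilde Y,\ 0<y'<y}\frac{\sqrt y+\sqrt{y'}}{\sqrt y-\sqrt{y'}}.$$

We first evaluate these products. The function
$\gamma(t)=\log\frac{1+\sqrt t}{1-\sqrt t}$ increases on $[0,1)$, has a
logarithmic singularity at $1$, and has integral $2$. Therefore
\begin{equation}
\log G=\sum_{j=2}^{3n-4}\sum_{i=1}^{j-1}\gamma(i/j)
=\sum_{j=2}^{3n-4}\big(2j+O(\log j)\big)=9n^2+O(n\log n).
\end{equation}
Only four points have been removed from $X$, so
$\Pi_+\Pi_-=\Pi\exp(O(n\log n))$. In $\Pi_+/\Pi_-$, the pairs of positive
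elements contribute $G$, and the pairs of opposite signs contribute $1$. A pair
$x<x'<0$ contributes $\eps_x\sigma_x\,\eps_{x'}\sigma_{x'}\,\gamma(x'/x)$ to
the logarithm. For fixed $x$, these terms alternate in sign and are monotone
in size, so their sum is $O(\log n)$. Thus
$\Pi_+/\Pi_-=G\exp(O(n\log n))$, and
\begin{equation}
\Pi_-=\Pi^{1/2}G^{-1/2}\exp(O(n\log n)).
\end{equation}

Now choose $s_i$ with $s_i^2=-z_i$. Let $S$ be the list consisting of
$\pm s_1,\dots,\pm s_d$ and the $\beta_w$ with $w\in Z$. It has $2d+n=5n-4$
terms, as many as $\tilde Y$. Cauchy's formula for the determinant of
$\mathbf A=\big(1/(s-\beta_y)\big)_{s\in S,\,y\in\tilde Y}$ reads
\begin{equation}
|\det\mathbf A|=\Pi_-\,|\Delta(z_1,\dots,z_d)|^2
\prod_{i=1}^d|2s_i|\,\Big|\frac{W(z_i)}{\tilde Q(z_i)}\Big|.
\end{equation}
For $s\in S$ and $y\in\tilde Y$, we have $|s^2-\beta_y^2|\geq1/4$. So
$1/|s-\beta_y|$ is at most $12|\beta_y|$ if $|s|\leq2|\beta_y|$, and at most
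$2/|s|$ otherwise. In both cases it is $O(n/|s|)$.

Next we pass to the Malmquist--Takenaka basis. For each positive
$y\in\tilde Y$, replace the column $1/(s-\beta_y)$ of $\mathbf A$ by
$$\frac1{s-\beta_y}\prod_{y'\in\tilde Y,\ 0<y'<y}
\frac{s+\beta_{y'}}{s-\beta_{y'}}.$$
By partial fractions, this is a triangular change of columns, and it
multiplies the determinant by $G$. Every $s\in S$ has
$|\operatorname{Im}s|\leq1/4$. So for $y'>0$ we have
$|s+\beta_{y'}|\leq|s-\beta_{y'}|+1/2$ and $|s-\beta_{y'}|\geq\sqrt{y'}/2$.
The product over $y'$ is thus at most
$\prod_{y'\in Y^+}(1+1/\sqrt{y'})\leq\exp\sqrt{2n}$ in absolute value.
Expanding the new determinant, we get
$$G\,|\det\mathbf A|\leq\exp(O(n^{3/2}))\prod_{s\in S}|s|^{-1}
\leq\exp(O(n^{3/2}))\prod_{i=1}^d|z_i|^{-1}.$$
By (4.3) and (4.2), the quantity to be estimated is at most
$$\Pi^{-1/2}G^{-1/2}\exp(O(n^{3/2}))\prod_{i=1}^d|z_i|^{-3/2}.$$
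The lemma now follows from (4.1).
\end{proof}

\begin{proof}[Proof of Theorem 4.1]
Let $l_1<\dots<l_d\leq d+3$ be the columns of $D_n$. Then
$\det(z_i^{l_j})=\Delta(z_1,\dots,z_d)\,s_\mu(z_1,\dots,z_d)$, where $s_\mu$
is the Schur polynomial of a partition with parts at most $4$. Its
coefficients are nonnegative and are bounded by those of a product of at most
four elementary symmetric polynomials. For $z\in\Gamma$ and $y\in Y^+$, we
have $1+|z|\leq2|z-y|$. So on $\Gamma^d$,
$$|s_\mu|\leq\prod_{i=1}^d(1+|z_i|)^4
\leq16^d\prod_{i=1}^d\Big|\frac{Q(z_i)}{\tilde Q(z_i)}\Big|.$$
Lemma 4.1 applies to all entries of $\M$. The integral form of the
Cauchy--Binet formula then gives
$$D_n=\frac1{d!}\int_{\Gamma^d}\Delta(z_1,\dots,z_d)^2\,s_\mu(z_1,\dots,z_d)
\prod_{i=1}^d\frac{W(z_i)\,\omega(z_i)\,dz_i}{2\pi\sqrt{-1}\,Q(z_i)}.$$
It remains to apply Lemma 4.2, together with $\omega=O(H)$, $d\leq2n$ and
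$\int_\Gamma|z|^{-3/2}|dz|<\infty$.
\end{proof}

\section{Divisibility of $D_n$}

For a prime $p$, let $h_p$ be the largest integer $h\geq0$ with $p^h\leq24n$.
For $3\leq\xi\leq24$, define
$$\begin{aligned}
\Phi(\xi)&=\min\Big(\frac\xi6,\ 1,\ \frac{24-\xi}6\Big),\\
\Psi(\xi)&=4\Big(1-\frac\xi6\Big)_++2\Big(1-\frac{5\xi}{24}\Big)_+
-2\Big(1-\frac\xi4\Big)_+\\
&\qquad-\frac32\Big(1-\frac{5\xi}{18}\Big)_++2\Big(1-\frac{7\xi}{24}\Big)_+.
\end{aligned}$$

\begin{theorem} The following estimates hold.
\begin{enumerate}
\item $\delta_p\geq-\frac72\,n\,h_p$ for every prime $p$.
\item $\delta_3\geq\frac34\,n^2-O(n\log n)$.
\item If $2n\leq p<3n$, then $\delta_p\geq-\frac72\,n+\frac18\,p-O(1)$.
\item If $3n\leq p\leq24n$, then
$$\delta_p\geq\pm\frac n2\,\Phi(p/n)-n\,\Psi(p/n)-O(1),$$
with the sign $+$ if $p$ is special and the sign $-$ if $p\in\N$.
\end{enumerate}
\end{theorem}

We begin with two ways of expanding $D_n$. For $U\subset Y$, let $\M_U$ be the
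matrix obtained from $\M$ by restricting the sum in (3.1) to $U$. For
$J\subset Y$, put
$$\Theta(J)=\Delta(J)^2\prod_{y\in J}\frac{W(y)}{Q'(y)}.$$
For a residue class $C$ modulo a power of $p$, put
$$t_C=\#(C\cap Y),\qquad t'_C=\#(C\cap Z),\qquad\tau_C=t_C-t'_C,\qquad
j_C=\#(C\cap J).$$

\begin{lemma} With this notation:
\begin{enumerate}
\item Each $j\times j$ minor of $\M_U$ is an integer linear combination of the
numbers $\Theta(J)\prod_{y\in J}R(y)$ with $J\subset U$ and $\#J=j$.
\item If $Y$ is partitioned into sets $U$, then $D_n$ is a signed sum of
products of minors of the $\M_U$, with one minor (possibly empty) for each $U$
and with total size $d$.
\item We have
$$v_p(\Theta(J))=\sum_Cj_C(j_C-\tau_C),\qquad
\frac12\,v_p(\Pi)=\sum_C\frac{\tau_C^2-t_C-t'_C}4,$$
where $C$ runs over the residue classes modulo $p,p^2,\dots,p^{h_p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) follows from the Cauchy--Binet formula, since $\Delta(J)$ divides every
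generalized Vandermonde determinant on $J$. (2) follows from multilinearity in
the rows and Laplace expansion.

(3) Distinct elements of $X$ differ by at most $24n$. So $v_p(x-x')$ is the
number of classes $C$ containing both $x$ and $x'$. Hence $C$ contributes
$j_C(j_C-1)+j_Ct'_C-j_C(t_C-1)$ to $v_p(\Theta(J))$, and
$\binom{t_C}2+\binom{t'_C}2-t_Ct'_C$ to $v_p(\Pi)$.
\end{proof}

Adding the two formulae in (3), we get
\begin{equation}
v_p(\Theta(J))+\frac12\,v_p(\Pi)
=\sum_C\left\{\Big(j_C-\frac{\tau_C}2\Big)^2-\frac{t_C+t'_C}4\right\}.
\end{equation}
For each modulus, the numbers $(t_C+t'_C)/4$ add up to $\#X/4=\frac32n$.

The next lemma is the source of the $3$-adic saving.

\begin{lemma}
Every entry of $\M_{Y^-}$ has $3$-adic valuation at least $-h_3$.
\end{lemma}

\begin{proof}
The set $Y^-$ is the union of two progressions with difference $6$. Let
$U=\{x_0<x_1<\dots<x_{n-1}\}$ be one of them. An entry of $\M_U$ is the
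divided difference $(RF)[x_0,\dots,x_{n-1}]$, where
$$F(x)=x^{i+l}\,W(x)\prod_{y\in Y\setminus U}\frac1{x-y}.$$
No element of $Y\setminus U$ is congruent to $x_0$ modulo $3$. So each factor
of $F$ has $3$-integral divided differences on $U$, and by Leibniz's rule so
does $F$. The same is true of $\eta$, since $3\nmid x_0$. By Lemma 2.2 (1),
$$R[x_0,\dots,x_m]=\frac1{6m}\,\eta[x_0,\dots,x_{m-1}]
\qquad(1\leq m\leq n-1).$$
This has valuation at least $-h_3$, as does $R(x_0)$. One more application of
Leibniz's rule proves the lemma.
\end{proof}

Finally we describe the residue classes modulo a prime $p\geq2n$. Here
$p\geq5$ and $h_p\leq1$, since $n\geq7$. The zero class contains $O(1)$
elements of $X$, and its contribution will go into the error terms. Any other
class is
$$C=\{r+jp\,;\,j\in\mathbb Z\},\qquad 0<r<p.$$
Its {\it type} is the number $\rho\in\{0,\dots,5\}$ with $r\equiv\rho p$
mod $6$, and its {\it position} is $u=r/p$. The number of classes of a given
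type with position in a given subinterval $I$ of $(0,1)$ is
\begin{equation}
\frac p6\,|I|+O(1).
\end{equation}
Put $\lambda=6n/p$. The number $r+jp$ can lie in $X$ only if
\begin{equation}
-\lambda\leq u+j\leq3\lambda.
\end{equation}
Suppose that (5.3) holds. If $j\geq0$, then $r+jp$ lies in $Y^+$ exactly when
$\rho+j\equiv0$ mod $6$. If $j<0$, it lies in $Y^-$ exactly when
$\rho+j\equiv\pm1$, and in $Z$ exactly when $\rho+j\equiv0$ mod $6$.

\begin{proof}[Proof of Theorem 5.1]
(1) Apply Lemma 5.1 (1) with $U=Y$. By Lemma 2.2 (2), the product of the
$R(y)$ over $J$ has valuation at least $-2nh_p$. So (5.1) gives
\begin{equation}
\delta_p\geq-\frac72\,n\,h_p+\min_J\sum_C\Big(j_C-\frac{\tau_C}2\Big)^2,
\end{equation}
which implies (1).

(2) Apply Lemma 5.1 (2) to $Y=Y^+\cup Y^-$. By Lemma 5.2, Lemma 5.1 (1) and
(5.1),
$$\delta_3\geq\min_{J\subset Y^+}\sum_C\Big(j_C-\frac{\tau_C}2\Big)^2
-O(n\log n).$$
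Modulo $3^h$ there are $2\cdot3^{h-1}$ classes prime to $3$. They have
$j_C=t'_C=0$, and together they contain the $2n$ elements of $Y^-$. By the
Cauchy--Schwarz inequality, their contribution is at least
$n^2/(2\cdot3^{h-1})$. The sum of these bounds over $1\leq h\leq h_3$ is
$\frac34n^2-O(n)$.

(3) Call a class {\it odd} if it contains an odd number of elements of $X$.
Then $\tau_C$ is odd, so the class contributes at least $1/4$ to the sum in
(5.4). Write $\lambda=2+\theta$ with $0<\theta\leq1$. The following table
lists the $j$ with $r+jp\in X$ for five of the six types.
$$\begin{array}{c|l|l|l}
\rho&\text{always present}&\text{present conditionally}&\text{odd when}\\ \hline
0&0,\,-1&6\ \text{ if }u\leq3\theta&u\leq3\theta\\
1&5,\,-1,\,-2&&\text{always}\\
2&4,\,-1,\,-2&-3\ \text{ if }u\geq1-\theta&u<1-\theta\\
3&3,\,-2&-3\ \text{ if }u\geq1-\theta&u\geq1-\theta\\
5&1&7\ \text{ if }u\leq3\theta-1&u>3\theta-1
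\end{array}$$
Every $u\in(0,1)$ satisfies at least three of the conditions in the last
column. By (5.2), there are at least $p/2-O(1)$ odd classes. This proves (3).

(4) Now $\lambda\leq2$, so only $-2\leq j\leq5$ can occur. Mark an element of
$Y$ by I if Lemma 2.2 (3) shows that $R$ is $p$-integral there, and by P
otherwise. Mark an element of $Z$ by Z. The possible elements of $C\cap X$ are
listed below. Each is present exactly when (5.3) holds.
$$\begin{array}{c|c|c|c}
\rho&j\geq0&j=-1&j=-2\\ \hline
0&\text{I}\ \ (j=0)&\text{I}&\\
1&\text{P}\ \ (j=5)&\text{Z}&\text{P}\\
2&\text{P}\ \ (j=4)&\text{I}&\text{Z}\\
3&\text{P}\ \ (j=3)&&\text{I}\\
4&\text{I}\ \ (j=2)&&\\
5&\text{I}\ \ (j=1)&&
\end{array}$$
Partition $Y$ according to the classes modulo $p$. Let $m_C$ be the least
valuation of a minor of $\M_{C\cap Y}$, the empty minor included, and put
$$\varphi_C=m_C+\frac{\tau_C^2-t_C-t'_C}4.$$
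By Lemma 5.1, we have $\delta_p\geq\sum_C\varphi_C$ and
$$\varphi_C\geq\min_{0\leq j\leq t_C}
\left\{\Big(j-\frac{\tau_C}2\Big)^2-\frac{t_C+t'_C}4-\min(j,\nu_C)\right\},$$
where $\nu_C$ is the number of elements of $C$ marked P. For the
configurations that occur, this gives
\begin{equation}
\begin{array}{c|c|c|c|c}
C\cap X&\emptyset,\ \text{I},\ \text{Z}&\text{II},\ \text{IZ},\ \text{PZ}
&\text{P}&\text{IP},\ \text{IPZ},\ \text{PPZ}\\ \hline
\varphi_C\geq&0&-1/2&-1&-3/2
\end{array}
\end{equation}

Consider type $0$ first. The configuration II occurs when $6\mid r$ and
$\max(0,p-6n)<r\leq\min(p,18n)$. So it occurs in $n\,\Phi(p/n)+O(1)$ classes.
For such a class, each entry of $\M_{C\cap Y}$ has the form
$$\frac{F(r)R(r)-F(r-p)R(r-p)}p,\qquad
F(x)=x^{i+l}\,W(x)\prod_{y\in Y\setminus C}\frac1{x-y}.$$
The numbers $F(r)$ and $F(r-p)$ are $p$-integral and congruent modulo $p$. If
$p$ is special, Lemma 2.2 (4) shows that the entry is $p$-integral. Then
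$m_C=0$ and $\varphi_C=1/2$. If $p\in\N$, we use $\varphi_C\geq-1/2$. So type
$0$ contributes at least $\pm\frac n2\Phi(p/n)-O(1)$, with the sign as stated.

Types $4$ and $5$ have $\varphi_C\geq0$. If $p\geq6n$, so do types $1$, $2$
and $3$, and $\Psi(p/n)=0$. It remains to treat these three types when
$\lambda=1+\theta$ with $0<\theta\leq1$. Then $j=-1$ always satisfies (5.3),
and $j=-2$ does so when $u\geq1-\theta$. For $i=0,1,2$, the index $j=3+i$ does
so when $u\leq\alpha_i$, where
$$\alpha_i=3\Big(\theta-\frac i3\Big)_+-3\Big(\theta-\frac{i+1}3\Big)_+.$$
The last two conditions hold together on an interval of length
$$\alpha'_i=(\alpha_i+\theta-1)_+
=4\Big(\theta-\frac{i+1}4\Big)_+-3\Big(\theta-\frac{i+1}3\Big)_+.$$
The integrals over $u\in(0,1)$ of the bounds (5.5) are therefore
$$\begin{aligned}
&-\tfrac12(\theta+\alpha_2+\alpha'_2)&&\text{for type $1$,}\\
&-\tfrac32\alpha_1-\tfrac12(\theta-\alpha'_1)&&\text{for type $2$,}\\
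&-\alpha_0-\tfrac12\alpha'_0&&\text{for type $3$.}
\end{aligned}$$
Their sum is
$$-\Big\{4\theta+2\big(\theta-\tfrac14\big)_+-2\big(\theta-\tfrac12\big)_+
-\tfrac32\big(\theta-\tfrac23\big)_++2\big(\theta-\tfrac34\big)_+\Big\}.$$
Multiply by $p/6$, as (5.2) requires, and substitute $\theta=6n/p-1$. The
result is $-n\,\Psi(p/n)$. This proves (4).
\end{proof}

\section{Linear independence of $q_p(2)$ and $q_p(3)$}

\begin{theorem}
There is an absolute constant $x_0$ with the following property. For all
integers $a,b,c$ with $(a,b)\neq(0,0)$ and all $x\geq x_0$,
$$\sum_{p\in\N,\ p\leq x}\log p\ \geq\ \frac x{70}-2\log H.$$
\end{theorem}

\begin{proof}
We insert the bounds of Theorem 5.1 into $\sum_p\delta_p\log p$. By the prime
number theorem, for a continuous function $F$ on a fixed interval
$[\xi_1,\xi_2]$ with $\xi_1>0$,
$$\sum_{\xi_1n\leq p\leq\xi_2n}F(p/n)\log p
=n\int_{\xi_1}^{\xi_2}F(\xi)\,d\xi+o(n).$$
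Also $\sum_{p<3n}h_p\log p=3n+o(n)$, since $h_p=1$ in this sum unless
$p\leq\sqrt{24n}$. The integrals we need are
$$\int_2^3\frac\xi8\,d\xi=\frac5{16},\qquad
\int_3^{24}\Phi(\xi)\,d\xi=\frac94+12+3=\frac{69}4,$$
and
$$\int_3^{24}\Psi(\xi)\,d\xi
=3+\frac{27}{40}-\frac14-\frac3{40}+\frac3{56}=\frac{953}{280}.$$
The last one comes from
$\int_3^{\xi_0}(1-\xi/\xi_0)\,d\xi=(\xi_0-3)^2/(2\xi_0)$. The primes $p>24n$
have $\delta_p\geq0$, and the terms $O(1)$ contribute $O(n)$ in total. Hence
$$\begin{aligned}
\sum_p\delta_p\log p\geq{}&
\Big(\frac34\log3-\frac{21}2+\frac5{16}+\frac{69}8-\frac{953}{280}+o(1)\Big)n^2\\
&-n\sum_{p\in\N,\ 3n\leq p\leq24n}\Phi(p/n)\log p.
\end{aligned}$$
Compare this with (3.2) and Theorem 4.1, and use $\Phi\leq1$. We obtain
$$\sum_{p\in\N,\ p\leq24n}\log p\geq(\kappa+o(1))\,n-2\log H,\qquad
\kappa=\frac34\log3-\frac{261}{560}=0.3578\ldots$$
Since $\kappa>24/70=0.3428\ldots$, the theorem follows on taking
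$n=\lfloor x/24\rfloor$.
\end{proof}

\begin{proof}[Proof of Theorems 1.1 and 1.2]
By Theorem 6.1, $\N$ has at least $(x/70-2\log H)/\log x$ elements up to $x$,
for $x\geq x_0$. So its lower density among the primes is at least $1/70$. For
$g=\pm2^a3^b$ we have $q_p(g)\equiv a\,q_p(2)+b\,q_p(3)$ mod $p$, and the case
$c=0$ is Theorem 1.1.

A nontrivial linear relation among $1$, $\log_{\A}2$ and $\log_{\A}3$ can be
written as $a\log_{\A}2+b\log_{\A}3=c$ with integers $a,b,c$ and
$(a,b)\neq(0,0)$. It would make $\N$ finite. This proves Theorem 1.2.
\end{proof}

The uniformity in Theorem 6.1 bounds the first prime at which a relation
fails.

\begin{corollary}
The least element of $\N$ is at most $\max(x_0,141\log H)$. In particular, for
an integer $g=2^a3^b\geq3$, there is a prime $5\leq p=O(\log\log g)$ with
$g^{p-1}\not\equiv1$ mod $p^2$.
\end{corollary}

\begin{proof}
The right-hand side in Theorem 6.1 is positive at $x=\max(x_0,141\log H)$. For
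the second statement, take $c=0$ and note that $H\leq\log g/\log2$.
\end{proof}

\noindent{\it Remark:} The order $\log H$ is best possible. If $a$ is the
product of the primes up to $x$ and $b=c=0$, then every prime $5\leq p\leq x$
is special, while $\log H\sim x$.

\medskip

For the remaining bases, we get the following.

\begin{corollary}
Let $m$ be a positive integer prime to $6$. With at most one exception, each
of the bases $g=2^a3^bm$ $(a,b\in\mathbb Z)$ has infinitely many primes $p$
with $g^{p-1}\not\equiv1$ mod $p^2$.
\end{corollary}

\begin{proof}
An exception has $\log_{\A}g=0$. The quotient of two exceptions would
contradict Theorem 1.1.
\end{proof}

\section{Some problems}

\noindent{\bf Problem 1:} Are there infinitely many non-Wieferich primes to
the base $5$, and to the base $10$? By Corollary 6.2, or already by [B], the
answer is yes for at least one of them. Our argument depends on the fact that
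$e$ is supported on the multiples of $3$. This delays the appearance of $p$ in
the denominators of $R$ (Lemma 2.2 (3)). We know of no equally economical sum
for $q_p(5)$.

\medskip

\noindent{\bf Problem 2:} Do the special primes have density zero? This is
open even for the base $2$; see [O].

\medskip

\noindent{\bf Problem 3:} Are $\log_{\A}2$ and $\log_{\A}3$ algebraically
independent over $\mathbb Q$? A first case would be to exclude quadratic
relations. The construction of Section 2 handles linear ones only.

\end{document}
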